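\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varphi}
\newcommand{\re}{{\mathbb R}}
\newcommand{\na}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\mN}{{\widetilde{\mathcal N}}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\omu}{{\overline\mu}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sign}{sign}

\renewcommand{\proofname}{{\bf Proof}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
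\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}

\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title[Zero entropy in every cohomology class.]
{Generic Ma\~n\'e sets have zero entropy\\ in every cohomology class.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\parskip +4pt

\begin{abstract}
After adding a $C^k$ generic potential to a Tonelli Lagrangian,
$2\le k\le\infty$, the Ma\~n\'e sets of all cohomology classes have zero
topological entropy. No hyperbolicity is assumed, the dimension is arbitrary,
and the property is also prevalent.
\end{abstract}

\maketitle

\tableofcontents

Throughout the paper $M$ is a smooth closed connected riemannian manifold of
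dimension $d\ge1$, and $\pi:TM\to M$ is the projection. We call $L:TM\to\re$ a
{\it Tonelli Lagrangian} if it is of class $C^2$ and
\begin{enumerate}[(i)]
\item $\partial^2_{vv}L(x,v)$ is positive definite at every $(x,v)\in TM$,
\item $L(x,v)/|v|_x\to+\infty$ as $|v|_x\to\infty$, uniformly in $x$.
\end{enumerate}
Its Euler--Lagrange flow on $TM$ is denoted by $\vr_t$.

For $\kappa\in\re$ let $\Phi_\kappa(x,y)$ be the infimum of
$\int_0^T[L(\gamma,\dot\gamma)+\kappa]\,dt$ over all $T>0$ and all absolutely
continuous curves $\gamma:[0,T]\to M$ from $x$ to $y$. The {\it critical value}
$c=c(L)$ is the least $\kappa$ for which $\Phi_\kappa$ is finite. Consider the
following two conditions on a curve $\gamma:\re\to M$, required for all $s<t$:
$$
\int_s^t\big[L(\gamma,\dot\gamma)+c\big]=\Phi_c(\gamma(s),\gamma(t)),
\qquad
\Phi_c(\gamma(s),\gamma(t))+\Phi_c(\gamma(t),\gamma(s))=0 .
$$
The curve is {\it semi-static} when the first one holds, and {\it static} when
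both hold. The velocity vectors of the semi-static curves form the
{\it Ma\~n\'e set} $\mN(L)$, and those of the static curves form the
{\it Aubry set} $\cA(L)$. A {\it minimizing measure} is a $\vr_t$-invariant
Borel probability with the least possible value of $\int L\,d\mu$. We write
$\htop(\mN(L))$ for the topological entropy of the flow of $L$ on $\mN(L)$.

A potential $\phi:M\to\re$ and a 1-form $\omega$ on $M$ are regarded as
functions on $TM$. All 1-forms are smooth. If $\omega$ is closed, then
$L-\omega$ has the same flow as $L$, and $\mN(L-\omega)$ depends only on
$[\omega]\in H^1(M,\re)$. It is the Ma\~n\'e set of that cohomology class.

Any smooth flow on $M$ embeds in a Ma\~n\'e set (see Remark~\ref{Rsharp}).
Ma\~n\'e \cite{Ma6,Ma7} conjectured that, nevertheless, for a generic potential
$\phi$ the minimizing measure of $L+\phi$ is carried by a periodic orbit or a
fixed point. This would imply that $\mN(L+\phi)$ has zero entropy.
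Contreras \cite{Czero} proved the latter statement, for each finite $k\ge2$, on a
residual subset of the open set
$$
\mathcal H^k(L)=\{\,\phi\in C^k(M,\re)\;|\;\mN(L+\phi)\text{ is hyperbolic}\,\}.
$$
He also observed that on surfaces the entropy always vanishes. In \cite{Csurf} he
showed that the Ma\~n\'e set is a periodic orbit or a fixed point on an open
dense subset of $\mathcal H^2(L)$. With the theorem of Contreras, Figalli and
Rifford \cite{CFR}, this settles the conjecture on surfaces in the $C^2$
topology. The $C^2$ closing theorems of Figalli and Rifford \cite{FR} assume
extra regularity of a critical solution or subsolution of the Hamilton--Jacobi
equation. As far as we know, for $d\ge3$ neither the density of
$\mathcal H^k(L)$ nor generic zero entropy has been established for any
$k\ge 2$.

We remove the hyperbolicity hypothesis, and we treat all cohomology classes with
one set of potentials. Following Hunt, Sauer and Yorke \cite{HSY}, a Borel set
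$\cP\subset C^k(M,\re)$ is {\it prevalent} if there is a random element $\xi$ of
$C^k(M,\re)$, with compactly supported law, such that for every
$\phi_0\in C^k(M,\re)$ one has $\phi_0+\xi\in\cP$ almost surely. Prevalent sets
are dense, and a countable intersection of prevalent sets is
prevalent~\cite{HSY}. In particular a prevalent $G_\delta$ set is residual.

\begin{MainThm}\label{TA}
Let $L_0$ be a Tonelli Lagrangian and $2\le k\le\infty$. There is a dense and
prevalent $G_\delta$ set $\cG\subset C^k(M,\re)$ such that
$$
\htop\big(\mN(L_0-\omega+\phi)\big)=0
$$
for every $\phi\in\cG$ and every closed 1-form $\omega$.
\end{MainThm}

Taking $\omega=0$ and intersecting $\cG$ with $\mathcal H^k(L_0)$ gives the main
theorem of \cite{Czero}.

In fact one potential works for infinite dimensional families of Lagrangians.
For $R\ge1$ let $K_R=\{(x,v)\in TM:|v|_x\le R\}$, and give $C(K_R)$ the supremum
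norm. For a nonempty set $\cF\subset C(K_R)$ let $H(\cF,\e)$ be the logarithm of
the least number of closed balls of radius $\e$ which cover $\cF$. We say that
$\cF$ is {\it thin} if
\begin{equation}\label{thin}
\forall\alpha>0\qquad\lim_{\e\to0}\e^\alpha\,H(\cF,\e)=0 .
\end{equation}
A family $\cL$ of Tonelli Lagrangians is {\it $\sigma$-thin} if for each
$R\in\na^+$ the set $\{L|_{K_R}:L\in\cL\}$ is contained in a countable union of
thin sets.

\begin{MainThm}\label{TB}
Let $\cL$ be a $\sigma$-thin family of Tonelli Lagrangians and $2\le k\le\infty$.
There is a dense and prevalent $G_\delta$ set $\cG\subset C^k(M,\re)$ such that
$\htop(\mN(L-\omega+\phi))=0$ for every $\phi\in\cG$, every $L\in\cL$ and every
closed 1-form $\omega$.
\end{MainThm}

For $k=\infty$ it is not enough to ask \eqref{thin} for one value of $\alpha$,
however small; see Remark~\ref{Rsharp}. The real analytic Lagrangians form a
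$\sigma$-thin family, so we obtain

\begin{MainCor}\label{CC}
Suppose that $M$ is real analytic and $2\le k\le\infty$. There is a dense and
prevalent $G_\delta$ set $\cG\subset C^k(M,\re)$ such that
$\htop(\mN(L-\omega+\phi))=0$ for every $\phi\in\cG$, every real analytic Tonelli
Lagrangian $L$ and every closed 1-form $\omega$.
\end{MainCor}

The method also gives a rate. For a Borel probability $\mu$ on $\mN(L)$, let
$N_\mu(n,\eta)$ be the least number of {\it dynamic balls}
$$
V(\theta,n,\eta)=\{\,\vartheta\in\mN(L)\;|\;
\forall t\in[0,n]\quad\dist(\vr_t\theta,\vr_t\vartheta)\le\eta\,\},
\qquad\theta\in\mN(L),
$$
whose union has $\mu$-measure at least $\frac12$. Distances in $TM$ refer to the
Sasaki metric.

\begin{MainThm}\label{TD}
Let $L_0$ be a Tonelli Lagrangian and $2\le k\le\infty$. There is a prevalent set
$\cP\subset C^k(M,\re)$ with the following property. For every $\phi\in\cP$ and
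every closed 1-form $\omega$ there are $B,n_0>0$ such that all minimizing measures
$\mu$ of $L_0-\omega+\phi$ satisfy
$$
N_\mu\big(n,\tfrac Bn\big)\le\exp\big(B\sqrt n\,\log n\big)
\qquad\text{for every integer }n\ge n_0 .
$$
\end{MainThm}

We do not obtain periodic minimizing measures, so Ma\~n\'e's conjecture itself is
not decided here.

The proof in \cite{Czero}, like that of the earlier theorem of Morris \cite{Mo} in
ergodic optimization, uses the short periodic orbits of Bressaud and Quas
\cite{BQ}, whose construction needs hyperbolicity. Our proof uses no periodic
orbits, no shadowing and no semicontinuity of the entropy. It has three parts.

In section~\ref{Salmost} we add a small random combination of bump functions of
radius $\rho$. With high probability the almost minimizing closed measures,
tested against the bumps, then lie near an affine subspace of low dimension.
In section~\ref{Sclosed} we cut a minimizing measure into orbit segments of length
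$n$ and change their weights, keeping the distribution of the endpoints fixed up
to a very small error. The results are almost minimizing closed measures. It
follows that, for most segments, the vector of times spent in the bumps takes
only $e^{o(n)}$ essentially different values. In section~\ref{Ssmall} we see that
this vector determines the trace of the segment up to an error of order $\rho$.
By the graph property, the order in which the trace is run through is then fixed
by about $n/\log\frac1\rho$ choices, each among $n^2+1$ options. This gives
$e^{o(n)}$ possibilities when $\log n\ll\log\frac1\rho$. The scales are chosen, and
the theorems are proved, in section~\ref{Sgeneric}. Appendices~\ref{AE}
and~\ref{AT} contain the facts about entropy and thin sets that we use.

Several ingredients have predecessors. Treating the action as a linear functional
on a convex set of measures which does not depend on $L$ is due to Ma\~n\'e
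\cite{Ma6}. Bernard and Contreras \cite{BC} used convex analysis to bound the
dimension of the set of minimizing measures in generic finite dimensional
families; see also Bernard \cite{Be}. Section~\ref{Salmost} is a quantitative
counterpart of their theorem. It is in the spirit of the isolation lemma of
\cite{MVV}, and it uses Minty's change of variables \cite{Mi}. Random series with
independent uniform coefficients were used to prove prevalence in ergodic
optimization by Bochi and Zhang \cite{BZ}, and by Gao, Shen and Zhang \cite{GSZ}
for analytic expanding circle maps. Hao, Koval and Li \cite{HKL} prove that zero
entropy, and then periodicity, are prevalent for Lipschitz functions on subshifts
of finite type. Their principle that competing periodic orbits must have the same
word frequencies is related to the conclusion of section~\ref{Sclosed}.

\section{The Aubry set.}\label{Saubry}

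A compactly supported finite Borel measure $\nu$ on $TM$ is {\it closed} if
$\int du\,d\nu=0$ for all $u\in C^1(M,\re)$. The next statement collects all that
we need from Aubry--Mather theory.

\begin{Theorem}\label{facts}
Let $L$ be a Tonelli Lagrangian.
\begin{enumerate}[(a)]
\item The flow $\vr_t$ is complete and of class $C^1$. The sets
$\cA(L)\subset\mN(L)$ are nonempty, compact and invariant.
\item The map $\pi|_{\cA(L)}$ is injective and its inverse is Lipschitz.
\item For a $\vr_t$-invariant Borel probability $\mu$ the following are equivalent:
$\mu$ is minimizing; $\int L\,d\mu=-c(L)$; $\mu(\cA(L))=1$; $\mu(\mN(L))=1$.
\item Every closed measure $\nu$ satisfies $\int[L+c(L)]\,d\nu\ge0$.
\end{enumerate}
\end{Theorem}

For (a) see \cite{CI,Fa}. Item (b) is Mather's graph theorem \cite{Mat}, in the
form of \cite[Theorem~VI]{Ma7}. For (c) see \cite[Theorems~II, IV and~V]{Ma7},
\cite{CDI} and \cite[\S1]{Czero}. For (d) see \cite[Theorem~1.6]{FS}.

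By (a) the map $(t,\theta)\mapsto\vr_t\theta$ is Lipschitz on
$[0,1]\times\cA(L)$. Together with (b) this gives $\Lambda=\Lambda(L)\ge2$ such
that for all $\theta,\vartheta\in\cA(L)$ and $t,t'\ge0$,
\begin{align}
\dist(\theta,\vartheta)&\le\Lambda\,\dist(\pi\theta,\pi\vartheta),\label{graph}\\
\dist(\vr_t\theta,\vr_t\vartheta)&\le\Lambda^{1+t}\dist(\theta,\vartheta),
\label{growth}\\
\dist(\vr_t\theta,\vr_{t'}\theta)&\le\Lambda\,|t-t'|.\label{speed}
\end{align}

Let $\cC_R$ be the set of closed probabilities supported in $K_R$. It is
nonempty, convex and weak* compact, and it does not depend on $L$. For
$F\in C(K_R)$ put
$$
\beta_R(F):=\min_{\nu\in\cC_R}\int F\,d\nu .
$$
Let $\cM_1(L)$ be the set of Borel probabilities on $\mN(L)$ which are invariant
under the time one map $\vr_1$. It contains all minimizing measures. For
$\mu\in\cM_1(L)$ write
$$
\omu:=\int_0^1(\vr_t)_*\mu\;dt .
$$

\begin{Lemma}\label{Lbar}
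Suppose that $\cA(L)\subset K_R$ and $\mu\in\cM_1(L)$. Then $\mu(\cA(L))=1$,
$\omu\in\cC_R$ and
$$
\int L\,d\omu=-c(L)=\beta_R(L).
$$
\end{Lemma}

\begin{proof}
The probability $\omu$ is invariant under the flow and is carried by $\mN(L)$. By
Theorem~\ref{facts}(c) it is carried by $\cA(L)$ and its action is $-c(L)$. Since
$\cA(L)$ is invariant, $\mu(\cA(L))=\omu(\cA(L))=1$. For $u\in C^1(M,\re)$ we have
$\int du\,d\omu=\int[u(\pi\vr_1\theta)-u(\pi\theta)]\,d\mu=0$, so
$\omu\in\cC_R$. The last equality follows from Theorem~\ref{facts}(d).
\end{proof}

\section{Almost minimizing measures.}\label{Salmost}

There is $C_0\ge1$ such that, for $0<r\le1$, a subset of $M$ whose points are at
mutual distance at least $r$ has at most $C_0r^{-d}$ elements. Fix
$0<\rho_0\le\frac17$ such that $C_0\rho_0\le1$ and $6\rho_0$ is less than the
injectivity radius of $M$. Fix a smooth function $\chi:\re\to[0,1]$ which equals
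$1$ on $]-\infty,4]$ and $0$ on $[9,+\infty[$.

For each $0<\rho\le\rho_0$ choose a maximal set $\{x_1,\dots,x_D\}\subset M$ of
points at mutual distance at least $\rho$. The balls of radius $\rho$ centered at
the $x_i$ cover $M$, and
\begin{equation}\label{boundD}
D=D(\rho)\le\rho^{-d-1}.
\end{equation}
Define $\psi=\psi^\rho=(\psi_1,\dots,\psi_D):M\to[0,1]^D$ by
$\psi_i(x):=\chi\big(\dist(x,x_i)^2/\rho^2\big)$. These functions are smooth, and
\begin{gather}
\psi_i(x)=1\ \text{ if }\dist(x,x_i)\le2\rho,\qquad
\psi_i(x)=0\ \text{ if }\dist(x,x_i)\ge3\rho,\label{bump}\\
\Vert\psi_i\Vert_{C^p}\le A_p\,\rho^{-2p}\qquad\text{for all }p\in\na,
\label{bumpnorm}
\end{gather}
where $A_p$ does not depend on $\rho$ or $i$. For $b\in\re^D$ write
$b\cdot\psi=\sum_ib_i\psi_i$. The norm $|\cdot|$ on $\re^D$ is the euclidean one.

Fix $R\ge1$. For $\nu\in\cC_R$ let $\Psi(\nu):=\int\psi\circ\pi\,d\nu$. For
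$F\in C(K_R)$ and $\e>0$ let
$$
\Delta_\rho(F,\e):=\Big\{\,\Psi(\nu)\;\Big|\;\nu\in\cC_R,\;
\int F\,d\nu\le\beta_R(F)+\e\,\Big\}.
$$
This is a nonempty compact convex subset of $[0,1]^D$. Since $\beta_R$ is
1-Lipschitz,
\begin{equation}\label{stable}
\Vert F-F'\Vert_{C(K_R)}\le2\e\quad\Longrightarrow\quad
\Delta_\rho(F,\e)\subset\Delta_\rho(F',5\e).
\end{equation}

\begin{Definition}\label{Dflat}
Let $j\in\na^+$. A function $F\in C(K_R)$ is {\it $(\rho,\e,j)$-flat} if there is
an affine subspace of $\re^D$ of dimension less than $j$ which is at distance at
most $\rho^{d+4}$ from each point of $\Delta_\rho(F,\e)$.
\end{Definition}

For $I\subset\{1,\dots,D\}$ let $\pr_I:\re^D\to\re^I$ be the coordinate
projection. We write $\vol$ for the Lebesgue measure on $\re^I$.

\begin{Lemma}\label{Lsimplex}
If $F$ is not $(\rho,\e,j)$-flat, then there is $I\subset\{1,\dots,D\}$ with
$\#I=j$ such that
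$$
\vol\big(\pr_I\Delta_\rho(F,\e)\big)\ge\big(\rho^{d+4}D^{-2}\big)^j .
$$
\end{Lemma}

\begin{proof}
Let $\delta=\rho^{d+4}$ and $\Delta=\Delta_\rho(F,\e)$. Take $p_0\in\Delta$. By
hypothesis we can choose successively $p_1,\dots,p_j\in\Delta$ so that $p_i$ is at
distance more than $\delta$ from the affine span of $p_0,\dots,p_{i-1}$. Then
$j\le D$, and the vectors $p_i-p_0$ span a parallelepiped of $j$-dimensional volume
at least $\delta^j$. By the Cauchy--Binet formula, the square of this volume is the
sum of the squares of the $j\times j$ minors of the matrix with columns $p_i-p_0$.
There are at most $D^j$ minors. So one of them, with set of rows $I$, has absolute
value at least $\delta^jD^{-j/2}$. The convex set $\pr_I\Delta$ contains the simplex
with vertices $\pr_Ip_i$, whose volume is at least $\delta^jD^{-j/2}/j!$. Finally
$j!\le D^j$.
\end{proof}

\begin{Lemma}\label{Lminty}
Let $F\in C(K_R)$, $\e>0$, $0<a\le1$, and let $I\subset\{1,\dots,D\}$ have $j\ge1$
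elements. If $b$ is uniformly distributed in $[0,a]^D$, then
$$
\EE\Big[\vol\big(\pr_I\Delta_\rho(F+b\cdot\psi,\e)\big)\Big]
\le\Big(\frac{\sqrt{8\e}}a\Big)^j .
$$
\end{Lemma}

\begin{proof}
The pairs $(b,\nu)\in[0,a]^D\times\cC_R$ with
$\int(F+b\cdot\psi)\,d\nu\le\beta_R(F+b\cdot\psi)+\e$ form a compact set. Hence so
do the pairs $(b,p)$ with $p\in\pr_I\Delta_\rho(F+b\cdot\psi,\e)$, and the volume
in the statement is a Borel function of $b$. By Fubini's theorem we may fix the
coordinates $b_i$, $i\notin I$, and absorb the corresponding terms in $F$. For
$b\in[0,a]^I$ write $F_b=F+\sum_{i\in I}b_i\psi_i$. We have to show that the compact
set
$$
Z:=\{\,(b,p)\in[0,a]^I\times[0,1]^I\;|\;p\in\pr_I\Delta_\rho(F_b,\e)\,\}
$$
has $2j$-dimensional measure at most $(8\e)^{j/2}$.

Let $(b,p),(b',p')\in Z$ come from measures $\nu,\nu'\in\cC_R$. Then
$$
\int F_b\,d\nu\le\int F_b\,d\nu'+\e,
\qquad
\int F_{b'}\,d\nu'\le\int F_{b'}\,d\nu+\e .
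$$
When we add these inequalities the integrals of $F$ cancel, and we get
\begin{equation}\label{monotone}
\langle b-b',\,p-p'\rangle\le2\e .
\end{equation}
The map $(b,p)\mapsto(b,z)=(b,p-b)$ preserves Lebesgue measure, and on $Z$ we have
$z\in[-1,1]^I$. If two points of $Z$ have the same $z$, then $p-p'=b-b'$, and
\eqref{monotone} gives $|b-b'|\le\sqrt{2\e}$. So each slice $z=\text{const}$ of the
image of $Z$ lies in a cube of side $\sqrt{2\e}$. The measure of $Z$ is therefore
at most $2^j(2\e)^{j/2}$.
\end{proof}

\begin{Proposition}\label{Prandom}
Let $\cF\subset C(K_R)$ be thin, $0<\rho\le\rho_0$ and $0<a\le1$. Put
\begin{equation}\label{defej}
\e:=a^2\rho^{8d+18},\qquad
j:=1+\Big\lceil\frac{H(\cF,\e)}{\log(1/\rho)}\Big\rceil .
\end{equation}
Let $\cU$ be the interior, in $C^0(M,\re)$, of the set
$$
\{\,\phi\in C^0(M,\re)\;|\;F+\phi\text{ is $(\rho,\e,j)$-flat for every }
F\in\cF\,\}.
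$$
If $b$ is uniformly distributed in $[0,a]^D$, then
$$
\forall\phi_0\in C^0(M,\re)\qquad\PP(\phi_0+b\cdot\psi\notin\cU)\le\rho .
$$
\end{Proposition}

\begin{proof}
Cover $\cF$ by closed balls of radius $\e$ with centers $F_1,\dots,F_N$, where
$\log N=H(\cF,\e)$. By \eqref{defej}, $N\rho^j\le\rho$. Call $b$ {\it bad} if for
some $l\le N$ and some $I$ with $\#I=j$,
$$
\vol\big(\pr_I\Delta_\rho(F_l+\phi_0+b\cdot\psi,\,5\e)\big)
\ge\big(\rho^{d+4}D^{-2}\big)^j .
$$
There are at most $ND^j$ pairs $(l,I)$. By Lemma~\ref{Lminty}, Markov's inequality,
\eqref{boundD} and \eqref{defej},
$$
\PP(b\text{ is bad})
\le N\Big(\frac{\sqrt{40\,\e}\;D^3}{a\,\rho^{d+4}}\Big)^j
\le N\big(\sqrt{40}\,\rho^2\big)^j\le N\rho^j\le\rho .
$$
Suppose that $b$ is not bad. By Lemma~\ref{Lsimplex} each function
$F_l+\phi_0+b\cdot\psi$ is $(\rho,5\e,j)$-flat. If $F\in\cF$ and
$\Vert\phi-\phi_0-b\cdot\psi\Vert_{C^0}\le\e$, then $F+\phi$ is within $2\e$ of one
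of these functions. By \eqref{stable} it is $(\rho,\e,j)$-flat. Hence
$\phi_0+b\cdot\psi\in\cU$.
\end{proof}

\section{Approximation by closed measures.}\label{Sclosed}

In this section and the next one we fix a Tonelli Lagrangian $L$ and $R\ge1$ with
$\cA(L)\subset K_R$. We write
$$
c=c(L),\qquad C_1:=\max_{K_R}|L+c| .
$$

\begin{Lemma}\label{Lreweight}
Let $\mu\in\cM_1(L)$, $n\in\na^+$ and $0<r\le\rho_0$. There is a Borel partition
$\cE$ of $\cA(L)$, with $\#\cE\le C_0^2\,r^{-2d}$, which has the following property.
For every Borel function $s:\cA(L)\to[-1,1]$ such that
\begin{equation}\label{balanced}
\forall E\in\cE\qquad\int_Es\,d\mu=0,
\end{equation}
there is $\nu_s\in\cC_R$ such that
\begin{equation}\label{smallaction}
\int L\,d\nu_s\le\beta_R(L)+4C_1r,
\end{equation}
and such that for every continuous $f:K_R\to[0,1]$,
\begin{equation}\label{response}
\bigg|\int s(\theta)\Big[\int_0^nf(\vr_t\theta)\,dt\Big]d\mu(\theta)
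-n\Big(\int f\,d\nu_s-\int f\,d\omu\Big)\bigg|\le2r .
\end{equation}
\end{Lemma}

\begin{proof}
Choose a Borel map $Q:M\to M$ which takes at most $C_0r^{-d}$ values and satisfies
$\dist(x,Q(x))\le r$ for all $x$. Let $\cE$ be the partition of $\cA(L)$ according
to the value of the pair $\big(Q(\pi\theta),Q(\pi\vr_n\theta)\big)$.

For $\theta\in\cA(L)$ let $\gamma_\theta$ be the concatenation of three curves:
\begin{itemize}
\item the unit speed minimal geodesic from $Q(\pi\theta)$ to $\pi\theta$,
\item the curve $t\mapsto\pi\vr_t\theta$, $0\le t\le n$,
\item the unit speed minimal geodesic from $\pi\vr_n\theta$ to
$Q(\pi\vr_n\theta)$.
\end{itemize}
The two geodesics are unique, and each of them lasts a time between $0$ and $r$.
The velocity of $\gamma_\theta$ stays in $K_R$. For $f\in C(K_R)$ the integral
$\int f(\gamma_\theta,\dot\gamma_\theta)\,dt$ is a bounded Borel function of
$\theta$. Given $s$ as in the statement, define a positive measure $\lambda_s$ on
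$K_R$ by
$$
\int f\,d\lambda_s:=\int\big(1+s(\theta)\big)
\Big[\int f(\gamma_\theta,\dot\gamma_\theta)\,dt\Big]d\mu(\theta).
$$
By Lemma~\ref{Lbar} and \eqref{balanced}, $(1+s)\mu$ is a probability on $\cA(L)$.
So the orbit segments contribute mass $n$ to $\lambda_s$, and the geodesics
contribute mass at most $2r$. The total mass $T_s$ of $\lambda_s$ lies in
$[n,n+2r]$. Let $\nu_s:=\lambda_s/T_s$.

For $u\in C^1(M,\re)$ we have
$$
\int du\,d\lambda_s=\int\big(1+s(\theta)\big)
\big[u(Q(\pi\vr_n\theta))-u(Q(\pi\theta))\big]\,d\mu(\theta).
$$
The function in square brackets has $\mu$-integral zero, because $\mu$ is
$\vr_n$-invariant. It is constant on each $E\in\cE$, so by \eqref{balanced} its
product with $s$ also has integral zero. Thus $\lambda_s$ is closed and
$\nu_s\in\cC_R$.

The functions $-s$ and $0$ also satisfy \eqref{balanced}, and
$\lambda_s+\lambda_{-s}=2\lambda_0$. By Theorem~\ref{facts}(d),
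$\int(L+c)\,d\lambda_{-s}\ge0$. By Lemma~\ref{Lbar},
$$
\int(L+c)\,d\lambda_0\le n\int(L+c)\,d\omu+2C_1r=2C_1r .
$$
Hence $\int(L+c)\,d\lambda_s\le4C_1r$. Since $T_s\ge1$ and $\beta_R(L)=-c$, this
gives \eqref{smallaction}.

Finally let $0\le f\le1$. The numbers
$$
\int f\,d\lambda_s-\int(1+s)\Big[\int_0^nf\circ\vr_t\,dt\Big]d\mu
\qquad\text{and}\qquad
\int f\,d\lambda_s-n\int f\,d\nu_s
$$
both lie in $[0,2r]$: the first one is the contribution of the geodesics, and the
second one equals $(T_s-n)\int f\,d\nu_s$. Subtract them and use
$\int\!\int_0^nf\circ\vr_t\,dt\,d\mu=n\int f\,d\omu$ to get \eqref{response}.
\end{proof}

From now on the parameters $\rho$, $\e$ and $n\in\na$ satisfy
\begin{equation}\label{param}
0<\rho\le\min\Big\{\rho_0,\frac1{128R}\Big\},\qquad
0<\e\le\rho^{2d+4},\qquad 2\le n\le\rho^{-1/2}.
\end{equation}
The {\it occupation vector} of $\theta\in\cA(L)$ is
$$
S(\theta):=\int_0^n\psi^\rho(\pi\vr_t\theta)\,dt\;\in[0,n]^D .
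$$

\begin{Proposition}\label{Poccupation}
Assume \eqref{param} and suppose that $L|_{K_R}$ is $(\rho,\e,j)$-flat. Let
$C_2:=C_0^2(1+4C_1)^{2d}$. For every $\mu\in\cM_1(L)$ there is a Borel set
$G\subset\cA(L)$ with $\mu(G)\ge\frac12$ which is a union of at most
$$
C_2\;\e^{-2d}\,\rho^{-(2d+6)j}
$$
sets $Z$ satisfying
\begin{equation}\label{sameS}
\forall\theta,\vartheta\in Z\qquad|S(\theta)-S(\vartheta)|\le\frac\rho{2R}.
\end{equation}
\end{Proposition}

\begin{proof}
Let $W\subset\re^D$ be the linear subspace parallel to the affine subspace in
Definition~\ref{Dflat}, so that $\dim W<j$. Let $P:\re^D\to\re^D$ be the orthogonal
projection onto $W^\perp$. Apply Lemma~\ref{Lreweight} with $r:=\e/(1+4C_1)$, and let
$\cE$ be the resulting partition. Then $\#\cE\le C_2\,\e^{-2d}$.

Let $s:\cA(L)\to[-1,1]$ satisfy \eqref{balanced}. By \eqref{smallaction} and
Lemma~\ref{Lbar}, both $\Psi(\nu_s)$ and $\Psi(\omu)$ belong to $\Delta_\rho(L,\e)$.
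Therefore $|P(\Psi(\nu_s)-\Psi(\omu))|\le2\rho^{d+4}$. Using \eqref{response} with
$f=\psi_i\circ\pi$ for $i=1,\dots,D$, and then \eqref{boundD} and \eqref{param}, we
obtain
\begin{equation}\label{sPS}
\Big|\int s\cdot PS\;d\mu\Big|\le2n\rho^{d+4}+2r\sqrt D\le4\rho^{d+3}.
\end{equation}

Write $\mu(g|\cE)$ for the function whose value on $E\in\cE$ is the $\mu$-average of
$g$ over $E$, or zero if $\mu(E)=0$. Let
$$
Y=(Y_1,\dots,Y_D):=PS-\mu(PS|\cE),
\qquad
s_i:=\tfrac12\big[\sign Y_i-\mu(\sign Y_i|\cE)\big].
$$
Then $|s_i|\le1$ and $s_i$ satisfies \eqref{balanced}. Both $s_i$ and $Y_i$ are
orthogonal in $L^2(\mu)$ to the functions which are constant on each $E\in\cE$.
Hence
$$
\int s_i\,(PS)_i\,d\mu=\int s_i\,Y_i\,d\mu=\tfrac12\int|Y_i|\,d\mu .
$$
By \eqref{sPS}, $\int|Y_i|\,d\mu\le8\rho^{d+3}$ for each $i$. Summing over $i$ and
using \eqref{boundD} we get $\int|Y|\,d\mu\le8\rho^2$. Let
$$
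G:=\Big\{\,\theta\in\cA(L)\;\Big|\;|Y(\theta)|\le\frac\rho{8R}\,\Big\}.
$$
By Markov's inequality, $\mu(G)\ge1-64R\rho\ge\frac12$. If $\theta,\vartheta\in G$
lie in the same element of $\cE$, then
\begin{equation}\label{normalpart}
|PS(\theta)-PS(\vartheta)|=|Y(\theta)-Y(\vartheta)|\le\frac\rho{4R}.
\end{equation}

The remaining component $S-PS$ lies in $W$, and its norm is at most
$n\sqrt D\le\rho^{-d-2}$. In orthonormal coordinates on $W$, cover
$[-\rho^{-d-2},\rho^{-d-2}]^{\dim W}$ by cubes of side $\rho^{d+3}$. We need at most
$(2\rho^{-2d-5}+1)^j\le\rho^{-(2d+6)j}$ cubes. Each of them has diameter at most
$\sqrt D\rho^{d+3}\le\rho^2\le\rho/(4R)$. For each $E\in\cE$ and each cube, let $Z$
be the set of $\theta\in G\cap E$ such that $(S-PS)(\theta)$ is in the cube. By
\eqref{normalpart} these sets satisfy \eqref{sameS}.
\end{proof}

\section{Small entropy for flat Lagrangians.}\label{Ssmall}

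Recall the constant $\Lambda$ from \eqref{graph}--\eqref{speed}.

\begin{Lemma}\label{Lorder}
Let $\rho$ and $n$ be as in \eqref{param}. If $Z\subset\cA(L)$ satisfies
\eqref{sameS}, then $Z$ can be covered by at most
$$
\exp\Big(3\log n+6\log\Lambda\cdot\frac{n\log n}{\log(1/\rho)}\Big)
$$
dynamic balls $V(\theta,n,10\Lambda^2/n)$.
\end{Lemma}

\begin{proof}
We may assume that $Z\ne\emptyset$. Fix $\theta_0\in Z$. We first show that
\begin{equation}\label{trace}
\forall\theta\in Z\quad\forall t\in[0,n]\quad\exists\tau\in[0,n]\qquad
\dist(\vr_t\theta,\vr_\tau\theta_0)\le4\Lambda\rho .
\end{equation}
Choose $i$ with $\dist(\pi\vr_t\theta,x_i)\le\rho$. The curve
$t'\mapsto\pi\vr_{t'}\theta$ has speed at most $R$. So by \eqref{bump},
$\psi_i(\pi\vr_{t'}\theta)=1$ whenever $|t'-t|\le\rho/R$. The set of such $t'$ in
$[0,n]$ has length at least $\rho/R$, hence $S_i(\theta)\ge\rho/R$. By
\eqref{sameS}, $S_i(\theta_0)>0$. By \eqref{bump} again, there is $\tau\in[0,n]$ with
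$\dist(\pi\vr_\tau\theta_0,x_i)\le3\rho$. Now \eqref{trace} follows from
\eqref{graph}.

Let
$$
\ell:=\frac{\log(1/\rho)}{2\log\Lambda},\qquad
J:=\big\{0,\tfrac1n,\tfrac2n,\dots,n\big\}.
$$
Then $\Lambda^\ell=\rho^{-1/2}$ and $\#J=n^2+1\le n^3$. For $\theta$, $t$, $\tau$ as
in \eqref{trace}, pick $\tau'\in J$ with $|\tau-\tau'|\le\frac1n$. By
\eqref{growth}, \eqref{speed} and $\sqrt\rho\le\frac1n$,
\begin{equation}\label{follow}
\forall u\in[0,\ell]\qquad
\dist(\vr_{t+u}\theta,\vr_{\tau'+u}\theta_0)
\le4\Lambda^2\sqrt\rho+\frac\Lambda n\le\frac{5\Lambda^2}n .
\end{equation}
Do this for $t=p\ell$, where $p=0,1,\dots,\lceil n/\ell\rceil-1$. In this way each
$\theta\in Z$ is assigned a word of length $\lceil n/\ell\rceil$ in the alphabet $J$.
The intervals $[p\ell,(p+1)\ell]$ cover $[0,n]$. So if $\theta$ and $\vartheta$ have
the same word, \eqref{follow} gives $\vartheta\in V(\theta,n,10\Lambda^2/n)$. The
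number of words is at most $n^{3(1+n/\ell)}$, which is the stated bound.
\end{proof}

\begin{Corollary}\label{Ccount}
There is $B=B(L,R)>0$ such that, if \eqref{param} holds and $L|_{K_R}$ is
$(\rho,\e,j)$-flat, then for every $\mu\in\cM_1(L)$,
$$
\log N_\mu\big(n,\tfrac Bn\big)\le
B\,\Big(\log\frac1\e+j\log\frac1\rho+\frac{n\log n}{\log(1/\rho)}\Big).
$$
\end{Corollary}

\begin{proof}
Apply Lemma~\ref{Lorder} to each set $Z$ given by Proposition~\ref{Poccupation}. We
find that $\log N_\mu(n,10\Lambda^2/n)$ is at most
$$
\log C_2+2d\log\frac1\e+(2d+6)\,j\log\frac1\rho
+3\log n+6\log\Lambda\cdot\frac{n\log n}{\log(1/\rho)} .
$$
Since $j\ge1$, $\log\frac1\rho\ge1$ and $\log n\le\log\frac1\rho$, the terms
$\log C_2$ and $3\log n$ are bounded by a constant multiple of $j\log\frac1\rho$.
\end{proof}

\section{Generic and prevalent potentials.}\label{Sgeneric}

\noindent{\bf Proof of Theorem~\ref{TB}.}
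Fix a finite dimensional space $\Omega$ of closed 1-forms which contains a
representative of each cohomology class. Adding an exact form to a Lagrangian
changes neither its flow nor its Ma\~n\'e set. So it is enough to consider
$\omega\in\Omega$. By Lemma~\ref{Lthin}(b) the family
$\{L-\omega:L\in\cL,\ \omega\in\Omega\}$ is $\sigma$-thin. After replacing $\cL$ by
this family we only have to treat $\omega=0$.

In Steps 1 to 3 we fix $R\in\na^+$ and a thin set $\cF\subset C(K_R)$, and we write
$H(\e)=H(\cF,\e)$.

\medskip
{\it Step 1.} {\sl The open sets.}

For $m,q\in\na^+$ let $\rho_m:=2^{-m}$ and $\e(m,q):=\rho_m^{\,2q+8d+18}$. By
\eqref{thin}, for each fixed $q$,
\begin{equation}\label{fixedq}
\lim_{m\to\infty}\tfrac1m\log\big(1+H(\e(m,q))\big)=0 .
\end{equation}
Let $q_m$ be the largest integer $q$ such that
\begin{equation}\label{defq}
1\le q\le\log m\qquad\text{and}\qquad\log\big(1+H(\e(m,q))\big)\le\frac mq .
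\end{equation}
By \eqref{fixedq} each fixed $q$ satisfies \eqref{defq} for all large $m$. So $q_m$
is defined for all $m$ from some $m_0$ on, and $q_m\to\infty$. Increase $m_0$ so that
$\rho_{m_0}\le\min\{\rho_0,\frac1{128R}\}$.

For $m\ge m_0$ apply Proposition~\ref{Prandom} with $\rho=\rho_m$ and
$a=a_m:=\rho_m^{\,q_m}$. It provides numbers $\e_m=\e(m,q_m)$ and $j_m$, and an open
set $\cU_m\subset C^0(M,\re)$. By \eqref{defej} and \eqref{defq},
\begin{equation}\label{sizes}
\log\frac1{\e_m}\le(8d+20)\,m\log m,\qquad
j_m\log\frac1{\rho_m}\le H(\e_m)+2m .
\end{equation}
Define
\begin{align*}
\cG(R,\cF)&:=\{\,\phi\in C^k(M,\re)\;|\;\phi\in\cU_m
\text{ for infinitely many }m\,\},\\
\cP(R,\cF)&:=\{\,\phi\in C^k(M,\re)\;|\;\phi\in\cU_m
\text{ for all large }m\,\}.
\end{align*}
The sets $\cU_m\cap C^k(M,\re)$ are open in $C^k(M,\re)$. Therefore $\cG(R,\cF)$ is a
$G_\delta$ set, and $\cP(R,\cF)$ is a Borel subset of it.

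\medskip
{\it Step 2.} {\sl Prevalence and density.}

Let $b^m$, $m\ge m_0$, be independent random vectors, with $b^m$ uniformly
distributed in $[0,a_m]^{D(\rho_m)}$. Put
$$
\xi_m:=b^m\cdot\psi^{\rho_m},\qquad\xi:=\sum_{m\ge m_0}\xi_m .
$$
By \eqref{boundD} and \eqref{bumpnorm},
$\Vert\xi_m\Vert_{C^p}\le A_p\,2^{-m(q_m-d-1-2p)}$. Since $q_m\to\infty$, the series
converges in every $C^p$ norm, uniformly with respect to the coefficients. So $\xi$
is a continuous map from a compact product of cubes into $C^\infty(M,\re)$, and its
law has compact support in $C^k(M,\re)$.

Let $\phi_0\in C^k(M,\re)$. Fix $m$, condition on all $b^{m'}$ with $m'\ne m$, and
apply Proposition~\ref{Prandom} to the potential $\phi_0+\sum_{m'\ne m}\xi_{m'}$.
This gives
$$
\PP(\phi_0+\xi\notin\cU_m)\le2^{-m}.
$$
By the Borel--Cantelli lemma, $\phi_0+\xi\in\cP(R,\cF)$ almost surely. Thus
$\cP(R,\cF)$ and $\cG(R,\cF)$ are prevalent, and in particular dense.

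\medskip
{\it Step 3.} {\sl Zero entropy.}

Let $\phi\in\cG(R,\cF)$, and let $L$ be a Tonelli Lagrangian such that
\begin{equation}\label{adapted}
L|_{K_R}\in\cF\qquad\text{and}\qquad\cA(L+\phi)\subset K_R .
\end{equation}
We show that $\htop(\mN(L+\phi))=0$.

Whenever $\phi\in\cU_m$, the function $(L+\phi)|_{K_R}$ is
$(\rho_m,\e_m,j_m)$-flat. Moreover $(\rho_m,\e_m,n)$ satisfies \eqref{param} for
every integer $2\le n\le2^{m/2}$. Apply Corollary~\ref{Ccount} to the Lagrangian
$L+\phi$ and use \eqref{sizes}. We obtain $B_1=B_1(L+\phi,R)$ such that
\begin{equation}\label{main}
\log N_\mu\big(n,\tfrac{B_1}n\big)\le
B_1\Big(m\log m+H(\e_m)+\frac{n\log n}m\Big)
\end{equation}
for all $\mu\in\cM_1(L+\phi)$, all $m\ge m_0$ with $\phi\in\cU_m$, and all integers
$2\le n\le2^{m/2}$.

Take $n_m:=\lceil m^2(1+H(\e_m))\rceil$. Then $n_m\to\infty$, and by \eqref{defq},
$$
\frac{\log n_m}m\le\frac{\log(2m^2)}m+\frac1{q_m}\longrightarrow0 .
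$$
In particular $n_m\le2^{m/2}$ for large $m$. Let $\eta>0$. For large $m$ we also have
$B_1/n_m\le\eta$. If in addition $\phi\in\cU_m$, then \eqref{main} gives
$$
\frac1{n_m}\log N_\mu(n_m,\eta)\le
B_1\Big(\frac{\log m}m+\frac1{m^2}+\frac{\log n_m}m\Big).
$$
The right hand side tends to zero, and $\phi\in\cU_m$ for infinitely many $m$. Hence
$$
\forall\mu\in\cM_1(L+\phi)\quad\forall\eta>0\qquad
\liminf_{n\to\infty}\tfrac1n\log N_\mu(n,\eta)=0 .
$$
By Corollary~\ref{Ckatok}, $\htop(\mN(L+\phi))=0$.

\medskip
{\it Step 4.} {\sl Conclusion.}

For each $R\in\na^+$ choose thin sets $\cF_{R,i}\subset C(K_R)$, $i\in\na$, whose
union contains $\{L|_{K_R}:L\in\cL\}$. Let
$$
\cG:=\bigcap_{R,i}\cG(R,\cF_{R,i}).
$$
This is a prevalent, hence dense, $G_\delta$ subset of $C^k(M,\re)$. Let
$\phi\in\cG$ and $L\in\cL$. Since $\cA(L+\phi)$ is compact, \eqref{adapted} holds for
some $R$ and some $\cF=\cF_{R,i}$. By Step~3, $\htop(\mN(L+\phi))=0$.
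\qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{TA} and Corollary~\ref{CC}.}
The family $\{L_0\}$ is $\sigma$-thin. By Lemma~\ref{Lthin}(c), so is the family of
all real analytic Tonelli Lagrangians. Apply Theorem~\ref{TB} to these families.
\qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{TD}.}
Fix a norm on the space $\Omega$ above. For $R\in\na^+$ let
$$
\cF_R:=\{\,(L_0-\omega)|_{K_R}\;:\;\omega\in\Omega,\ \Vert\omega\Vert\le R\,\}.
$$
By Lemma~\ref{Lthin}(a), $\cF_R$ is thin and $H(\cF_R,\e)=O(\log\frac1\e)$. By
Step~2 the set $\cP:=\bigcap_R\cP(R,\cF_R)$ is prevalent.

Let $\phi\in\cP$. Exact forms do not change the minimizing measures, so we may take
$\omega\in\Omega$. Choose $R$ such that \eqref{adapted} holds for $L=L_0-\omega$ and
$\cF=\cF_R$. Given $n$, let $m:=\lceil\sqrt n\,\rceil$. If $n$ is large, then
$\phi\in\cU_m$ and $n\le2^{m/2}$, so \eqref{main} holds for every minimizing measure
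of $L+\phi$. By \eqref{sizes}, $H(\e_m)=O(m\log m)$. Therefore each of the three
terms on the right of \eqref{main} is $O(\sqrt n\log n)$, with constants which do not
depend on $\mu$.
\qed

\appendix

\section{Entropy.}\label{AE}

Let $f$ be a homeomorphism of a compact metric space $X$, and let $\mu$ be an
$f$-invariant Borel probability. Let $N^f_\mu(n,\eta)$ be the least number of open
balls of radius $\eta$, for the metric $\max_{0\le i<n}\dist(f^ix,f^iy)$, whose union
has measure at least $\frac12$.

\begin{Theorem}[Katok {\cite[Theorem~1.1]{Ka}}]\label{Tkatok}
If $\mu$ is ergodic, then
$$
h_\mu(f)=\lim_{\eta\to0}\,\liminf_{n\to\infty}\tfrac1n\log N^f_\mu(n,\eta).
$$
\end{Theorem}

\begin{Theorem}[Variational principle, {\cite[Corollary~8.6.1]{Wa}}]\label{Tvar}
The topological entropy of $f$ is the supremum of $h_\mu(f)$ over the ergodic
$f$-invariant Borel probabilities $\mu$.
\end{Theorem}

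\begin{Corollary}\label{Ckatok}
Let $L$ be a Tonelli Lagrangian. Suppose that
$\liminf_n\frac1n\log N_\mu(n,\eta)=0$ for all $\mu\in\cM_1(L)$ and all $\eta>0$.
Then $\htop(\mN(L))=0$.
\end{Corollary}

\begin{proof}
The number $\htop(\mN(L))$ is the topological entropy of $f=\vr_1|_{\mN(L)}$. The
dynamic ball $V(\theta,n,\eta)$ lies in the open ball of radius $2\eta$ about
$\theta$ for the metric above. Hence $N^f_\mu(n,2\eta)\le N_\mu(n,\eta)$. By
Theorem~\ref{Tkatok} all ergodic measures of $f$ have zero entropy, and
Theorem~\ref{Tvar} gives the result.
\end{proof}

\section{Thin sets.}\label{AT}

We use the following estimate of Kolmogorov and Tikhomirov \cite{KT}. If $\cF$ is a
set of functions on a compact cube in $\re^N$ which is bounded in the $C^p$ norm,
$p\ge1$, then for the supremum norm
\begin{equation}\label{KT}
H(\cF,\e)=O(\e^{-N/p})\qquad\text{as }\e\to0 .
\end{equation}
The estimate carries over to a compact subset of an $N$-manifold covered by finitely
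many coordinate cubes, if $\cF$ is $C^p$ bounded on each cube. Indeed, each cube gives
a partition of $\cF$ into $\exp O(\e^{-N/p})$ classes of diameter at most $\e$ on that
cube, and one takes the common refinement of these partitions.

\begin{Lemma}\label{Lthin}\quad
\begin{enumerate}[(a)]
\item A nonempty bounded subset $\cF$ of a finite dimensional affine subspace of
$C(K_R)$ has $H(\cF,\e)=O(\log\frac1\e)$. In particular it is thin.
\item If $\cL$ is $\sigma$-thin and $\Omega$ is a finite dimensional space of
1-forms, then $\{L-\omega:L\in\cL,\ \omega\in\Omega\}$ is $\sigma$-thin.
\item If $M$ is real analytic, the real analytic Tonelli Lagrangians form a
$\sigma$-thin family.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) A bounded set in a normed space of dimension $N$ is covered by $O(\e^{-N})$ balls
of radius $\e$.

(b) We have $H(\cF+\cF',2\e)\le H(\cF,\e)+H(\cF',\e)$, so the sum of two thin sets is
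thin. By (a), $\{-\omega|_{K_R}:\omega\in\Omega\}$ is a countable union of thin sets.

(c) Cover $K_R$ by finitely many compact cubes, each inside an analytic chart of $TM$.
For $A\in\na^+$ consider the smooth functions $L$ on $TM$ such that
$|\partial^\alpha L|\le A^{|\alpha|+1}\alpha!$ on each cube, for every multi-index
$\alpha$. Let $\cF_A$ be the set of their restrictions to $K_R$. By Cauchy's estimates,
each real analytic $L$ restricts to an element of some $\cF_A$. By \eqref{KT},
$H(\cF_A,\e)=O(\e^{-2d/p})$ for every $p$. So $\cF_A$ is thin.
\end{proof}

\begin{Remark}\label{Rsharp}
Suppose that $M$ carries a smooth vector field $X$ whose flow has positive
topological entropy. Ma\~n\'e's Lagrangian $L_X(x,v)=\frac12|v-X(x)|_x^2$ is
nonnegative and vanishes along the integral curves of $X$. So $c(L_X)=0$, these curves
are semi-static, and $\htop(\mN(L_X))>0$. Thus Theorem~\ref{TA} does not hold for all
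potentials.

For $p\ge2$ consider the family
$$
\cL_p:=\{\,L_X-g\;:\;g\in C^p(M,\re),\ \Vert g\Vert_{C^p}\le1\,\}.
$$
By \eqref{KT} its restriction to any $K_R$ satisfies $H=O(\e^{-d/p})$. For every smooth
$\phi$ with $\Vert\phi\Vert_{C^p}<1$, the Lagrangian $L=L_X-\phi$ belongs to $\cL_p$
and $\htop(\mN(L+\phi))>0$. So the conclusion of Theorem~\ref{TB} fails for $\cL_p$ on
a nonempty open subset of $C^\infty(M,\re)$. Since $p$ is arbitrary, no single exponent
$\alpha>0$ is sufficient in \eqref{thin} when $k=\infty$.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{Be}
P.~Bernard, \emph{On the number of Mather measures of Lagrangian systems},
Arch. Ration. Mech. Anal. \textbf{197} (2010), 1011--1031.

\bibitem{BC}
P.~Bernard and G.~Contreras, \emph{A generic property of families of Lagrangian
systems}, Ann. of Math. (2) \textbf{167} (2008), 1099--1108.

\bibitem{BZ}
J.~Bochi and Y.~Zhang, \emph{Ergodic optimization of prevalent super-continuous
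functions}, Int. Math. Res. Not. (2016), no.~19, 5988--6017.

\bibitem{BQ}
X.~Bressaud and A.~Quas, \emph{Rate of approximation of minimizing measures},
Nonlinearity \textbf{20} (2007), 845--853.

\bibitem{Czero}
G.~Contreras, \emph{Generic hyperbolic Ma\~n\'e sets have zero entropy},
arXiv:2408.01474.

\bibitem{Csurf}
G.~Contreras, \emph{Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces},
arXiv:2408.01009.

\bibitem{CDI}
G.~Contreras, J.~Delgado and R.~Iturriaga, \emph{Lagrangian flows: the dynamics of
globally minimizing orbits. II}, Bol. Soc. Brasil. Mat. (N.S.) \textbf{28} (1997),
155--196.

\bibitem{CFR}
G.~Contreras, A.~Figalli and L.~Rifford, \emph{Generic hyperbolicity of Aubry sets on
surfaces}, Invent. Math. \textbf{200} (2015), 201--261.

\bibitem{CI}
G.~Contreras and R.~Iturriaga, \emph{Global minimizers of autonomous Lagrangians},
22$^{\rm o}$ Col\'oquio Bras. Mat., IMPA, Rio de Janeiro, 1999.

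\bibitem{Fa}
A.~Fathi, \emph{Weak KAM theorem in Lagrangian dynamics}, lecture notes, tenth
preliminary version, 2008.

\bibitem{FS}
A.~Fathi and A.~Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the
Hamilton--Jacobi equation}, Invent. Math. \textbf{155} (2004), 363--388.

\bibitem{FR}
A.~Figalli and L.~Rifford, \emph{Closing Aubry sets I, II}, Comm. Pure Appl. Math.
\textbf{68} (2015), 210--285 and 345--412.

\bibitem{GSZ}
R.~Gao, W.~Shen and R.~Zhang, \emph{Typicality of periodic optimization over an
expanding circle map}, arXiv:2501.10949.

\bibitem{HKL}
Z.~Hao, I.~Koval and Z.~Li, \emph{Prevalence of the periodicity of maximizing
measures}, arXiv:2611.34744.

\bibitem{HSY}
B.~R. Hunt, T.~Sauer and J.~A. Yorke, \emph{Prevalence: a translation-invariant
``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. (N.S.)
\textbf{27} (1992), 217--238.

\bibitem{Ka}
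A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

\bibitem{KT}
A.~N. Kolmogorov and V.~M. Tikhomirov, \emph{$\e$-entropy and $\e$-capacity of sets in
function spaces}, Uspekhi Mat. Nauk \textbf{14} (1959), no.~2, 3--86.

\bibitem{Ma6}
R.~Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian
systems}, Nonlinearity \textbf{9} (1996), 273--310.

\bibitem{Ma7}
R.~Ma\~n\'e, \emph{Lagrangian flows: the dynamics of globally minimizing orbits},
Bol. Soc. Brasil. Mat. (N.S.) \textbf{28} (1997), 141--153.

\bibitem{Mat}
J.~N. Mather, \emph{Action minimizing invariant measures for positive definite
Lagrangian systems}, Math. Z. \textbf{207} (1991), 169--207.

\bibitem{Mi}
G.~J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J.
\textbf{29} (1962), 341--346.

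\bibitem{Mo}
I.~D. Morris, \emph{Maximizing measures of generic H\"older functions have zero
entropy}, Nonlinearity \textbf{21} (2008), 993--1000.

\bibitem{MVV}
K.~Mulmuley, U.~V. Vazirani and V.~V. Vazirani, \emph{Matching is as easy as matrix
inversion}, Combinatorica \textbf{7} (1987), 105--113.

\bibitem{Wa}
P.~Walters, \emph{An introduction to ergodic theory}, Graduate Texts in Math.~79,
Springer, 1982.

\end{thebibliography}

\end{document}
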